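# MONOTONE TRANSPORTS OF STATIONARY RANDOM MEASURES AND STATIONARY INCREMENTS

Claude

*Autonomous unpublished manuscript*

We study gradients of convex functions that carry Lebesgue measure to a stationary random measure on $\mathbb R^d$. The first main result is a Brenier theorem: every stationary random measure with sample intensity one has exactly one stationary convex potential with unit mean Hessian. No transport cost needs to be finite, and no mixing or regularity is assumed. The second main result is a one-to-one correspondence between Palm measures and monotone maps with stationary increments. It extends to all dimensions the classical description of a stationary point process on the line by its spacings. The third main result is a Liouville theorem classifying all monotone transports, stationary or not, to a typical realization of the Poisson process.

**1. Introduction.** Let $\lambda$ be Lebesgue measure on $\mathbb R^d$, and let $\eta$ be a stationary random measure with sample intensity 1. A *monotone map* is the gradient $T=\nabla\psi$ of a convex function $\psi:\mathbb R^d\to\mathbb R$. It is a *monotone transport* to $\eta$ if the image measure $T_\#\lambda$ equals $\eta$. These are the transports that are locally optimal for the quadratic cost. The Legendre transform $u=\psi^*$ is the *potential* of $T$, and it solves the Monge–Ampère equation $Mu=\eta$. Along with $T$, each $T(\cdot-b)$ is a monotone transport to $\eta$, with potential $u(x)+b\cdot x$. We therefore consider potentials modulo affine functions, and call a potential *stationary* if its equivalence class is. This asks less than that $T$ be an invariant allocation rule in the sense of Last and Thorisson [20].

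Sections 3 and 4 establish existence and uniqueness of stationary potentials, Section 5 applies this to Palm measures, and Sections 6 and 7 treat transports that are not assumed stationary. We describe the three parts in turn, together with earlier work.

EXISTENCE AND UNIQUENESS (SECTIONS 3 AND 4). For finite measures, monotone transports exist and are unique by the theorems of Brenier [4] and McCann [21]. The periodic case is due to Cordero-Erausquin [8]. For stationary random measures, Last and Thorisson [20] proved that invariant transports exist as soon as the sample intensities agree, and they asked for constructions. Huesmann and Sturm [17] and Huesmann [15] obtained a unique optimal invariant transport when the mean cost is finite.

For the quadratic cost this excludes the planar Poisson process. In that case Huesmann, Mattesini and Otto [16] showed that no invariant monotone matching exists, and they note that the same holds for allocations. Goldman, Huesmann and Otto [11] used a quantitative regularity theory to construct, along a subsequence of tori, a monotone transport to the planar Poisson process whose potential has stationary second differences.

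Theorem 4.1 shows that a stationary potential exists for *every* $\eta$, that it is unique, and that it is a function of $\eta$. In particular, the optimal transports on large tori converge along the full sequence. As in Minkowski's problem, uniqueness starts from a Brunn–Minkowski inequality. The new step is to settle the case of equality in infinite volume, for arbitrary singular measures, by playing the Prékopa–Leindler inequality against the Cauchy–Schwarz inequality. For finite measures, Prékopa's inequality was used in a related uniqueness problem in [9].

PALM MEASURES (SECTION 5). On the line, Palm versions of stationary point processes correspond one-to-one to stationary sequences of spacings; see [19], Theorem 11.4. In higher dimensions, Palm measures have been characterized by Mecke's equation [23], by point-stationarity [26, 13] and by mass-stationarity [20]. One can also label the points equivariantly by $\mathbb Z$ or $\mathbb Z^n$ [14, 27], but such labellings involve arbitrary choices. To our knowledge, no canonical counterpart of the sequence of spacings has been found.

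Theorem 5.1 supplies one. Palm versions of stationary random measures are exactly the images of $\lambda$ under monotone maps with stationary increments. Once the map is normalized to be asymptotic to the identity, the correspondence is one-to-one.

CLASSIFICATION (SECTIONS 6 AND 7). By the theorem of Jörgens, Calabi and Pogorelov, every convex solution of $Mu=\lambda$ on $\mathbb R^d$ is quadratic. Caffarelli and Li [6, 7] extended this to compact perturbations of $\lambda$ and to smooth positive periodic densities. Jin, Li, Tran and Tu [18] treat periodic measures.

Theorem 7.2 is a Liouville theorem that uses no periodicity, only a bound on the discrepancy. It shows that, almost surely, the monotone transports to a Poisson process form a finite-dimensional family, with one member for each translation and each positive definite matrix of determinant 1. The main ingredient is Theorem 6.1: the difference of two potentials is approximately harmonic on large scales, however small its amplitude. We borrow the use of contact sets from [5, 25], the compactness scheme from [3] and the normalization of sections from [6]. For uniformly elliptic equations, the large-scale regularity of differences was studied in [2].

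**2. Preliminaries on random measures and convex functions.** We write $B_r$ for the open ball of radius $r$ about 0, and $\Lambda:=[0,1)^d$. For a locally finite measure $\mu$ and a function $u$ on $\mathbb R^d$, put
$$\theta_s\mu:=\mu(\cdot+s),\quad \theta_su:=u(\cdot+s),\quad \mu_R:=R^{-d}\mu(R\,\cdot),\quad u_R:=R^{-2}u(R\,\cdot).$$
Convergence of measures is vague convergence.

The *sample intensity* of a stationary random measure $\eta$ is $\hat\eta:=\mathbb E[\eta(\Lambda)\mid\mathcal I]\in[0,\infty]$, where $\mathcal I$ is the invariant $\sigma$-field. By the ergodic theorem, $\eta_R(B_1)\to\hat\eta\lambda(B_1)$ a.s. as $R\to\infty$, and $\eta_R\to\hat\eta\lambda$ a.s. on $\{\hat\eta<\infty\}$. If $0<\hat\eta<\infty$, we may pass to $\eta/\hat\eta$. So the assumption $\hat\eta=1$ is only a normalization.

Let $\eta$ be a flow-adapted random measure on a space $\Omega$ with a measurable flow $(\theta_s)$. The *Palm measure* of a $\sigma$-finite stationary measure $\mathbb P$ is
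$$\mathbb P_\eta:=\iint\mathbf 1\{x\in\Lambda,\ \theta_x\omega\in\cdot\}\,\eta(\omega,dx)\,\mathbb P(d\omega).$$
We use Mecke's theorem ([23]; see also [20], Section 2). A $\sigma$-finite measure $\mathbb Q$ with $\mathbb Q(\eta=0)=0$ is a Palm measure iff
$$\mathbb E_{\mathbb Q}\int g(\theta_x\omega,-x)\,\eta(dx)=\mathbb E_{\mathbb Q}\int g(\omega,x)\,\eta(dx)\tag{2.1}$$
for all measurable $g\ge0$. In that case $\mathbb Q=\mathbb P_\eta$ for a unique $\mathbb P$ with $\mathbb P(\eta=0)=0$.

Let $u$ be convex on an open convex set $O$, with subdifferential $\partial u$. Its *Monge–Ampère measure* is $Mu(E):=\lambda(\partial u(E))$. The following facts can be found in [10, 12].

(M1) Almost every $p\in\partial u(O)$ belongs to $\partial u(x)$ for only one $x$. We have $M(cu)=c^dMu$ for $c>0$, and $M(u+v)\ge Mu$ for convex $v$. The measure $Mu$ depends continuously on $u$ under locally uniform convergence.

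(M2) If $u,v$ are convex and $D:=\{u<v\}$ has compact closure in $O$, then $Mv(D)\le Mu(D)$.

(M3) If $O$ is bounded and $\mu$ is a finite measure on $O$, there is a unique convex $u\in C(\bar O)$ with $Mu=\mu$ and $u=0$ on $\partial O$. It satisfies $|u(x)|^d\le C_d\,(\operatorname{diam}O)^{d-1}\operatorname{dist}(x,\partial O)\,\mu(O)$.

(M4) If $B_1\subset O\subset B_d$ and $\mu=\lambda$ in (M3), then $u$ is smooth. At distance at least $r$ from $\partial O$, we have $C^{-1}I\le D^2u\le CI$ and $|D^3u|\le C$, where $C=C(d,r)$.

Suppose that $\eta$ charges every half-space and that $\nabla\psi$ is a monotone transport to $\eta$. The domain of $u=\psi^*$ is convex and carries $\eta$, so it is all of $\mathbb R^d$. Moreover $Mu=\eta$. Conversely, if $u$ is convex and superlinear with $Mu=\eta$, then $\nabla u^*$ is a monotone transport to $\eta$.

Let $\mathbf C$ be the space of convex functions on $\mathbb R^d$ modulo affine functions. We represent a class by its member with $u(0)=0$ and $\int_{B_1}\nabla u=0$, and use the topology of locally uniform convergence. Then $\mathbf C$ is Polish, and the shifts and $M$ are continuous. For a symmetric matrix $A$, put $q_A(x):=x\cdot Ax/2$, and let $q:=q_I$. Define
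$$\mathbf C_1:=\{u\in\mathbf C:\ u_R\to q\text{ locally uniformly as }R\to\infty\}.$$
This set is shift invariant. The Legendre transform of a function with class in $\mathbf C_1$ again has its class in $\mathbf C_1$. Since $M(u_R)=(Mu)_R$, we have $(Mu)_R\to\lambda$ for $u\in\mathbf C_1$.

For $p\in\partial u(0)$, put $\tilde u(x):=u(x)-u(0)-p\cdot x$. Then
$$0\le\tilde u\le C_d\,r^{2-d}\Delta u(B_{2r})\quad\text{on }B_r.\tag{2.2}$$
Indeed, the radial derivative of $\tilde u$ on $\partial B_{2r}$ is at least $\tilde u/(2r)$. Also, $\tilde u$ is nonnegative and subharmonic, so on $B_r$ it is bounded by a constant times its mean over $\partial B_{2r}$.

LEMMA 2.1. *Let $u$ be a stationary random element of $\mathbf C$ such that $\Delta u$ has a.s. finite sample intensity. Put $\hat A:=\mathbb E[D^2u(\Lambda)\mid\mathcal I]$. Then a.s. $u_R\to q_{\hat A}$ locally uniformly, and $Mu$ has sample intensity $\det\hat A$.*

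PROOF. Apply the ergodic theorem to the nonnegative measures $\partial_{ee}u$, for finitely many directions $e$. This gives $D^2u_R\to\hat A\lambda$. By (2.2), the functions $\tilde u_R$ are locally bounded. Each limit point has Hessian $\hat A$ and attains its minimum 0 at the origin, so it equals $q_{\hat A}$. The affine part $(u-\tilde u)_R$ tends to 0. The last assertion follows from (M1). $\square$

**3. Concavity and rigidity.** This section is deterministic. Its goal is the following inequality, together with its case of equality.

THEOREM 3.1. *Let $u_0,u_1\in\mathbf C_1$ satisfy $Mu_0=Mu_1=\eta$, and put $w:=(u_0+u_1)/2$. Then $Mw\ge\eta$. If $Mw=\eta$, then $u_0-u_1$ is affine.*

We need a coupling. It is a local version of the generalized geodesics of [1], Section 9.3.

LEMMA 3.2. *Let $u_0,u_1$ be convex on an open convex set $O$. Let $\nu$ be a locally finite measure on $O$ with $Mu_i\ge a_i^d\nu$, where $a_0,a_1>0$. Then there is a measure $\pi$ on triples $(x,p_0,p_1)$ with $p_i\in\partial u_i(x)$, whose $x$-marginal is $\nu$, and whose images under $p_0$, $p_1$ and $p_0+p_1$ are at most $a_0^{-d}\lambda$, $a_1^{-d}\lambda$ and $(a_0+a_1)^{-d}\lambda$, respectively.*

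PROOF. Assume first that $\nu$ has compact support in $O$. By (M1), $\partial u_i$ has an a.e. defined inverse $T_i$. Let $\rho_i$ be the measure on $\partial u_i(O)$ with density $(d\nu/dMu_i)\circ T_i$. It has bounded support, and $\rho_i\le a_i^{-d}\lambda$. The measure $\gamma_i:=(T_i,\mathrm{id})_\#\rho_i$ couples $\nu$ and $\rho_i$, and it is carried by the graph of $\partial u_i$. It is therefore the unique optimal coupling for the quadratic cost [4].

Let $\nu_n=f_n\lambda$ be mollifications of $\nu$, and let $\nabla\chi_{i,n}$ be the Brenier map from $\nu_n$ to $\rho_i$. McCann's Jacobian equation [22] gives $\det D^2\chi_{i,n}\ge a_i^df_n$, $\nu_n$-a.e. By the concavity of $\det^{1/d}$,
$$\det D^2(\chi_{0,n}+\chi_{1,n})\ge(a_0+a_1)^df_n\qquad\nu_n\text{-a.e.}$$
By the change of variables formula in [22], the image of $\nu_n$ under $\nabla\chi_{0,n}+\nabla\chi_{1,n}$ is then at most $(a_0+a_1)^{-d}\lambda$.

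Let $\pi$ be a weak limit point of $(\mathrm{id},\nabla\chi_{0,n},\nabla\chi_{1,n})_\#\nu_n$. By the stability of optimal couplings, its $(x,p_i)$-marginal is $\gamma_i$. The three bounds pass to the limit.

For general $\nu$, restrict to compact sets exhausting $O$ and take a vague limit point. No mass is lost, because $\partial u_i$ is bounded on compact sets. $\square$

COROLLARY 3.3. *Let $\sigma$ be a locally finite measure on $O$. If $Mu_i\ge f_i^d\sigma$ for measurable $f_0,f_1\ge0$, then $M(u_0+u_1)\ge(f_0+f_1)^d\sigma$.*

PROOF. In the setting of Lemma 3.2,
$$\nu(E)\le\pi\big(p_0+p_1\in\partial(u_0+u_1)(E)\big)\le(a_0+a_1)^{-d}M(u_0+u_1)(E).$$
Apply this to the restriction of $\sigma$ to $\{f_0\ge a_0,\ f_1\ge a_1\}$, for rational $a_i>0$. Where $f_0$ or $f_1$ vanishes, use (M1). $\square$

PROOF OF THEOREM 3.1. The inequality follows from Corollary 3.3. Assume that $Mw=\eta$. Take $\pi$ from Lemma 3.2 with $\nu=\eta$ and $a_0=a_1=1$, and put $p:=(p_0+p_1)/2$. The image $\rho$ of $\pi$ under $p$ satisfies $\rho\le\lambda$. Since $p\in\partial w(x)$, the map $\nabla w^*$ carries $\rho$ to $\eta$. It also carries $\lambda$ to $Mw=\eta$, which is locally finite. Hence $\rho=\lambda$.

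For $\pi$-a.e. triple,
$$w^*(p)=x\cdot p-w(x)=\tfrac12\big(u_0^*(p_0)+u_1^*(p_1)\big).$$
Fix $y\in\mathbb R^d$. Put $F_i:=y\cdot p_i-u_i^*(p_i)$ and $Z(v):=\int e^{y\cdot z-v^*(z)}\,dz$. For $v=u_0,u_1,w$, this integral is positive and finite. By the Cauchy–Schwarz inequality,
$$Z(w)=\int e^{(F_0+F_1)/2}\,d\pi\le\Big(\int e^{F_0}d\pi\int e^{F_1}d\pi\Big)^{1/2}\le\big(Z(u_0)Z(u_1)\big)^{1/2}.\tag{3.1}$$
On the other hand, $w^*((z_0+z_1)/2)\le(u_0^*(z_0)+u_1^*(z_1))/2$ for all $z_0,z_1$. So the Prékopa–Leindler inequality [24] gives $Z(w)\ge(Z(u_0)Z(u_1))^{1/2}$. Both inequalities in (3.1) are therefore equalities.

The second equality shows that the image of $\pi$ under $p_0$ is $\lambda$. The first shows that $F_1-F_0$ is $\pi$-a.e. constant. Taking for $y$ the origin and the coordinate vectors, we find constants $b$ and $c$ with
$$p_1-p_0=b,\qquad u_1^*(p_1)-u_0^*(p_0)=c,\qquad\pi\text{-a.e.}$$
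Thus $u_1^*(\cdot+b)=u_0^*+c$ almost everywhere, and everywhere by continuity. This means that $u_1(x)=u_0(x)+b\cdot x-c$. $\square$

**4. Existence and uniqueness of stationary potentials.** We can now prove the stationary form of Brenier's theorem.

THEOREM 4.1. *Let $\eta$ be a stationary random measure on $\mathbb R^d$ with sample intensity 1. There is exactly one stationary probability measure on $\mathbf C_1$ under which $Mu$ is distributed as $\eta$. Under this measure, $u$ is a.s. a measurable function of $Mu$.*

We call this function of $\eta$ the *stationary potential* of $\eta$.

PROOF. We begin with existence. For $L>0$, let $\eta^L$ be the $L\mathbb Z^d$-periodic extension of $c_L\eta|_{L\Lambda}$, where $c_L:=L^d/\eta(L\Lambda)$. If $\eta(L\Lambda)=0$, put $\eta^L:=\lambda$. By [8], there is a convex function $u^L$, unique up to a constant, such that $u^L-q$ is periodic and $Mu^L=\eta^L$.

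Let $V$ be independent of $\eta$ and uniform on $L\Lambda$. Then $\theta_Vu^L$ is a stationary random element of $\mathbf C$, and by periodicity the mean of its Laplacian is $d\cdot\lambda$. By (2.2), these elements are tight. Let $u$ be a limit in distribution along a sequence $L\to\infty$. It is stationary, and $\mathbb E\,\Delta u(\Lambda)\le d$ by Fatou's lemma.

On any fixed ball, $\theta_V\eta^L$ agrees with $c_L\theta_V\eta$ with probability tending to 1, and $c_L\to1$ a.s. Hence $Mu$ is distributed as $\eta$. Lemma 2.1 now gives $\det\hat A=1$ a.s., while $\mathbb E\operatorname{tr}\hat A\le d$. The inequality between the arithmetic and geometric means forces $\hat A=I$. So $u\in\mathbf C_1$ a.s.

For uniqueness, take two probability measures as in the statement, possibly the same one twice. Realize them by $u_0$ and $u_1$ with $Mu_0=Mu_1=\eta$, conditionally independent given $\eta$. The pair $(u_0,u_1)$ is stationary. Put $w:=(u_0+u_1)/2$.

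By Theorem 3.1, $Mw-\eta$ is a nonnegative random measure, and it is stationary. Since $w\in\mathbf C_1$, we have $(Mw-\eta)_R\to0$. Its sample intensity therefore vanishes, and $Mw=\eta$ a.s. By Theorem 3.1 again, $u_0=u_1$ in $\mathbf C$ a.s. So the two probability measures coincide, and the conditional distribution of $u$ given $\eta$ is a point mass. $\square$

Since all limit points in this proof coincide, we obtain the infinite-volume limit of optimal transport on the torus.

COROLLARY 4.2. *As $L\to\infty$, the pair $(\theta_V\eta,\theta_Vu^L)$ converges in distribution to $(\eta,u)$, where $u$ is the stationary potential of $\eta$.*

An *allocation rule* is a random map $\tau$, defined on a stationary probability space, that satisfies $\tau(\theta_s\omega,p-s)=\tau(\omega,p)-s$. For these we obtain uniqueness without any assumption on the cost.

COROLLARY 4.3. *Let $\eta$ be flow-adapted with sample intensity 1. If an allocation rule $\tau$ is a monotone transport to $\eta$, then its potential is the stationary potential. Any two such rules differ a.s. by a translation of the argument.*

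PROOF. The potential $u$ of $\tau$ is stationary in $\mathbf C$. The distribution of $\tau(p)-p$ does not depend on $p$, so $\tau(Rp)/R\to p$ in probability. By monotonicity this convergence is locally uniform in probability, and hence so is the convergence $u_R\to q$. In particular, $(\Delta u)_R(B_1)$ is bounded in probability, so $\Delta u$ has finite sample intensity. Lemma 2.1 gives $u\in\mathbf C_1$ a.s., and Theorem 4.1 applies. $\square$

REMARK 4.4. By a linear change of variables, Theorem 4.1 also holds with $q$ replaced by $q_A$, for any positive definite $A$ of determinant 1.

**5. Palm measures and stationary increments.** Let $\psi$ be a stationary random element of $\mathbf C_1$. By stationarity and Fubini's theorem, $\psi$ is a.s. differentiable at any given point. So we may choose the representative with $\psi(0)=0$ and $\nabla\psi(0)=0$. Put $T:=\nabla\psi$. Stationarity of $\psi$ says that
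$$T_s:=T(s+\cdot)-T(s)\overset d=T,\qquad s\in\mathbb R^d,$$
and the condition $\psi\in\mathbf C_1$ says that $T(p)=p+o(|p|)$.

DEFINITION 5.0. A random map $T$ obtained in this way is a *normalized monotone map with stationary increments*.

THEOREM 5.1. *Associating with the distribution of $T$ the distribution of $T_\#\lambda$ defines a bijection from the distributions of normalized monotone maps with stationary increments onto the Palm measures of stationary random measures with sample intensity 1.*

PROOF. Let $T=\nabla\psi$ be such a map. Put $\eta:=T_\#\lambda$, and let $u\in\mathbf C_1$ be the class of $\psi^*$, so that $Mu=\eta$. Since $T_s(-s)=-T(s)$, stationarity of the increments and Fubini's theorem give
$$\mathbb E\int g(T_s,-s,-T(s))\,ds=\mathbb E\int g(T,s,T(s))\,ds\tag{5.1}$$
for all measurable $g\ge0$. The potential of $T_s$ is $\theta_{T(s)}u$. Apply (5.1) to functions $g$ that depend only on the class of the potential and on the last argument. The result is (2.1) for the distribution of $u$ on $\Omega=\mathbf C$.

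Hence this distribution is the Palm measure of a $\sigma$-finite stationary measure $\mathbb P'$ with $\mathbb P'(Mu=0)=0$. As $\mathbf C_1$ is invariant, it carries $\mathbb P'$. The Palm measure has mass 1, so $\int(Mu)_R(B_1)\,d\mathbb P'=\lambda(B_1)$ for all $R$. The integrand tends to $\lambda(B_1)$. Thus $\mathbb P'$ is finite by Fatou's lemma, and the mean ergodic theorem shows that its mass is 1. So the distribution of $\eta$ is the Palm measure of a stationary random measure with sample intensity 1.

Next we prove injectivity. By Mecke's theorem, the distribution of $\eta$ determines that of $Mu$ under $\mathbb P'$. By Theorem 4.1 it determines $\mathbb P'$, and hence the distribution of $u$. It remains to recover the distribution of $T$.

Since $\psi$ is differentiable at 0, we have $T(p)\to0$ as $p\to0$, and so $\eta(B_1)>0$. Use (5.1) with $g(T,s,x)=f(T)\mathbf 1\{x\in B_1\}/\eta(B_1)$. This gives
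$$\mathbb Ef(T)=\mathbb E\int f(T_s)\,\frac{\mathbf 1\{T(s)\in B_1\}}{\eta(T(s)+B_1)}\,ds.$$
The inner integral does not change if the argument of $T$ is translated. It is therefore a function of $u\in\mathbf C_1$, and injectivity follows.

Finally we prove surjectivity. Let $\eta$ be stationary with sample intensity 1, and let $u$ be its stationary potential. Put $\psi:=u^*$ and $T:=\nabla\psi$. Define a probability measure on $\mathbf C_1$ by
$$\mathbb Q(f):=\mathbb E\int\mathbf 1\{T(p)\in\Lambda\}\,f(\theta_p\psi)\,dp.$$
Fix $s\in\mathbb R^d$ and a measurable $f\ge0$. For $i,j\in\mathbb Z^d$, put
$$m(i,j):=\mathbb E\int\mathbf 1\{T(p-s)\in\Lambda+i,\ T(p)\in\Lambda+j\}\,f(\theta_p\psi)\,dp.$$
Replacing $u$ by $\theta_zu$ replaces $T$ by $T(\cdot+b)-z$, for some $b$. So $m(i+z,j+z)=m(i,j)$ for $z\in\mathbb Z^d$, and therefore $\sum_jm(0,j)=\sum_im(i,0)$. This reads $\mathbb Q(f\circ\theta_s)=\mathbb Q(f)$, so $\mathbb Q$ is stationary.

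The normalized map belonging to $\theta_p\psi$ carries $\lambda$ to $\theta_{T(p)}\eta$. Under $\mathbb Q$, the image of $\lambda$ thus has distribution $\mathbb E\int_\Lambda\mathbf 1\{\theta_x\eta\in\cdot\}\,\eta(dx)$. This is the Palm measure of $\eta$. $\square$

EXAMPLE 5.2. Let $\eta$ be a simple point process. Then $T$ takes finitely many values on each bounded set, and its fibres are, up to null sets, the cells $\partial u(x)$ with $x\in\operatorname{supp}\eta$. They form a stationary tessellation of $\mathbb R^d$ by convex polytopes of volume 1. Across a face, $T$ jumps by the difference of the two corresponding points of $\eta$. For $d=1$, the cells are the unit intervals of a uniformly shifted copy of $\mathbb Z$, and the jumps are the spacings of the Palm version. This is the classical correspondence.

REMARK 5.3. Equation (5.1) is Mecke's equation for the random measure $(\mathrm{id},T)_\#\lambda$ on the group $\mathbb R^d\times\mathbb R^d$. By Theorem 6.3 of [20], this measure is mass-stationary. So a monotone transport can always be chosen mass-stationary, even when it cannot be chosen invariant.

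**6. Differences of potentials.** From now on no stationarity is assumed. We first show that the Monge–Ampère equation linearizes to Laplace's equation on large scales, whatever the fine structure of its right-hand side.

THEOREM 6.1. *Let $u_n,w_n$ be convex near $\bar B_1$, with $Mu_n=Mw_n$. Assume that both sequences converge to $q$ uniformly on $\bar B_1$, and that $\varepsilon_n:=\max_{\bar B_1}|w_n-u_n|>0$. Then a subsequence of $\varphi_n:=(w_n-u_n)/\varepsilon_n$ converges locally uniformly in $B_1$ to a harmonic function.*

PROOF. Put $\mu_n:=Mu_n$, so that $\mu_n\to\lambda$ in $B_1$. For $K\in\mathbb N$, let $G^+_{n,K}$ and $G^-_{n,K}$ be the convex envelopes on $\bar B_1$ of $u_n+\varphi_n/K$ and $w_n-\varphi_n/K$, respectively. Let $E^\pm_{n,K}\subset B_1$ be the sets where the envelopes touch these functions.

The measure $MG^\pm_{n,K}$ is carried by $E^\pm_{n,K}$. Indeed, a supporting hyperplane at a point outside this set supports the envelope along a segment, and the slopes of such hyperplanes form a null set by (M1).

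We claim that, as soon as $t:=K\varepsilon_n<1$,
$$MG^\pm_{n,K}\le\mu_n.\tag{6.1}$$
Since $w_n=(1-t)u_n+t(u_n+\varphi_n/K)$, the convex function $v:=(1-t)u_n+tG^+_{n,K}$ lies below $w_n$ and touches it on $E^+_{n,K}$. So $\partial v\subset\partial w_n$ on this set, and $Mv\le\mu_n$ there. Write $\mu_n=f^d\sigma$ and $MG^+_{n,K}=g^d\sigma$ for a common dominating measure $\sigma$. Corollary 3.3 gives $(1-t)f+tg\le f$, that is $g\le f$, $\sigma$-a.e. on $E^+_{n,K}$. This proves (6.1) for the plus sign. For the minus sign, exchange $u_n$ and $w_n$.

Pass to a subsequence along which $G^\pm_{n,K}\to G^\pm_K$ locally uniformly in $B_1$, for every $K$. Then $|G_K^\pm-q|\le1/K$ and $MG^\pm_K\le\lambda$. Let $\varphi_*(x)$ and $\varphi^*(x)$ be the lower and upper limits of $\varphi_n(y)$ as $n\to\infty$ and $y\to x$. They satisfy
$$G_K^+\le q+\varphi_*/K,\qquad G^-_K\le q-\varphi^*/K.\tag{6.2}$$

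We show first that $\varphi_*=\varphi^*$ a.e. By (6.2), the set $\{\varphi_*<\varphi^*\}$ is contained in the open set $O_K:=\{G_K^++G_K^-<2q\}$, for every $K$. At a point of $E^+_{n,K}\cap E^-_{n,K}$ we have $G^+_{n,K}+G^-_{n,K}=u_n+w_n$. For large $n$, the two contact sets are therefore disjoint within any given compact subset of $O_K$. By (6.1), it follows that $MG_K^++MG_K^-\le\lambda$ on $O_K$. Thus, for $r<1$,
$$\lambda(O_K\cap B_r)\le(\lambda-MG^+_K)(B_r)+(\lambda-MG^-_K)(B_r).$$
The right-hand side tends to 0 as $K\to\infty$, because $G^\pm_K\to q$.

We show next that $\varphi_*$ is superharmonic. Otherwise there are a quadratic polynomial $P$ with $\Delta P>0$ and a closed ball $W\subset B_1$, with centre $x_0$ and radius $r$, such that $P\le\varphi_*$ on $W$ with equality at $x_0$. For large $K$, the function $Q:=q+P/K$ is convex and $\det D^2Q>1$.

Let $|y-x_0|\le r/2$, and let $\ell$ be the tangent plane of $Q$ at $y$. On $W$ we have $\ell\le Q\le u_n+\varphi_n/K+o(1)$, uniformly as $n\to\infty$. On $\bar B_1\setminus W$ we have $\ell\le q-r^2/8+C/K$, with $C$ depending only on $P$. If $K$ is large, this is also below $u_n+\varphi_n/K$ for large $n$. Hence $\ell\le G_K^+$.

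So $G^+_K\ge Q$ near $x_0$, with equality at $x_0$ by (6.2). Apply (M2) near $x_0$ to $G_K^+$ and $Q-\kappa|x-x_0|^2+\kappa r^2/8$, for a small $\kappa>0$. This contradicts $MG_K^+\le\lambda$.

By symmetry, $\varphi^*$ is subharmonic. A superharmonic and a subharmonic function that agree a.e. agree everywhere and are harmonic. The equality $\varphi_*=\varphi^*$ is the asserted locally uniform convergence. $\square$

Let $\mathbf A$ be the set of positive definite symmetric matrices of determinant 1.

COROLLARY 6.2. *Let $u,w$ be convex on $\mathbb R^d$ with $Mu=Mw$. Assume that $u_R\to q_A$ for some $A\in\mathbf A$, and that $w(x)-u(x)=O(|x|^{2-\beta})$ as $|x|\to\infty$, for some $\beta\in(0,1)$. Then $w-u$ is affine.*

PROOF. After a linear change of variables, $A=I$. Let $e(R)$ be the minimum, over affine $\ell$, of $\max_{\bar B_R}|w-u-\ell|$. Suppose that $e(R)>0$ for large $R$. Apply Theorem 6.1 to $u_R$ and $(w-\ell)_R$, where $\ell$ is the minimizer. A harmonic function bounded by 1 on $B_1$ is within $C_d\vartheta^2$ of an affine function on $\bar B_\vartheta$, for $\vartheta\le1/2$. So
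$$\limsup_{R\to\infty}e(\vartheta R)/e(R)\le C_d\vartheta^2.$$
Choose $\vartheta$ with $C_d\vartheta^2<\vartheta^{2-\beta/2}$. Then $e(R)$ grows at least like $R^{2-\beta/2}$, a contradiction. $\square$

**7. Classification of monotone transports.** To classify all solutions of $Mu=\eta$, we need a rate of equidistribution.

DEFINITION 7.1. A locally finite measure $\eta$ is *well spread* if there is $\gamma\in(0,1)$ such that, for all large $R$, every parallelepiped $\Pi\subset B_R$ with $\lambda(\Pi)\ge R^{1-\gamma}$ satisfies
$$|\eta(\Pi)-\lambda(\Pi)|\le R^{-\gamma}\lambda(\Pi).$$

THEOREM 7.2. *Let $\eta$ be well spread. There is $\beta\in(0,1)$ such that every convex $u:\mathbb R^d\to\mathbb R$ with $Mu=\eta$ satisfies*
$$u(x)=q_A(x)+O(|x|^{2-\beta}),\qquad|x|\to\infty,\tag{7.1}$$
*for some $A\in\mathbf A$. For each $A\in\mathbf A$ there is exactly one such $u$, up to affine functions.*

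EXAMPLE 7.3. A Poisson process $\eta$ of intensity 1 is a.s. well spread, with $\gamma=1/4$. To see this, round the normals and offsets of the $2d$ faces of a parallelepiped to a sufficiently fine grid. This gives a family of at most $n^{C}$ subsets of $B_n$, such that every parallelepiped in $B_n$ lies between two members whose volumes differ by at most 1. A member $S$ with $\lambda(S)\ge n^{3/4}/2$ satisfies $|\eta(S)-\lambda(S)|\le n^{-1/4}\lambda(S)/4$, except with probability at most $2\exp(-cn^{1/4})$. The Borel–Cantelli lemma gives the assertion.

Therefore, *almost surely, the monotone transports from $\lambda$ to the Poisson process are exactly the maps*
$$T_A(\cdot-b),\qquad A\in\mathbf A,\ b\in\mathbb R^d,$$
*where $T_A$ is the gradient of the Legendre transform of a solution satisfying* (7.1). By convexity, $T_A(p)=A^{-1}p+O(|p|^{1-\beta/2})$. So there is, up to translation, exactly one monotone transport with sublinear displacement, and its potential is the stationary potential. For $d\ge3$, it is the optimal allocation of [17].

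We prepare the proof with an approximation lemma. Call a bounded open convex set $S\ni0$ *thick* if $\lambda(S)\ge(\operatorname{diam}S)^{1-\gamma/2}$, and call $\lambda(S)^{2/d}$ its *size*. Given $\tau>0$, say that a function $u$ has property $\mathcal P(h,A)$ if
$$|u-q_A|\le k\,h^{-\tau/4}\ \text{ on }\{q_A\le k\},\qquad\text{for all }k\in I_h:=[h^{1-2\tau},h^{1-\tau}].$$
If $u$ has $\mathcal P(h,A)$ and $\mathcal P(h',A')$, where $h'\le h$ and $I_h\cap I_{h'}\ne\varnothing$, then by homogeneity
$$|q_A-q_{A'}|\le2(h')^{-\tau/4}\max(q_A,q_{A'}).\tag{7.2}$$

LEMMA 7.4. *Let $\eta$ be well spread. There are $\tau\in(0,1/4)$ and $h_*$ with the following property. Let $S$ be thick, of size $h\ge h_*$. Let $u\in C(\bar S)$ be convex and constant on $\partial S$, with $Mu=\eta$ in $S$. Assume that either $u$ is minimal at 0, or $S$ is an ellipsoid centred at 0. Let $p\in\partial u(0)$ and $\tilde u:=u-u(0)-p\cdot x$. Then $\tilde u$ has $\mathcal P(h,A)$ for some $A\in\mathbf A$. In the second case, $S$ is a sublevel set of $q_A$.*

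PROOF. Constants $c,C$ depend only on $d$, and $h$ is taken large. Put $R:=\operatorname{diam}S$, so that $R\ge c\sqrt h$. By John's lemma, there is an affine map $\Phi$ with $B_1\subset S':=\Phi(S)\subset B_d$. In the second case we take $S'=B_1$. Let $J:=|\det\Phi|$, so that $J^{2/d}$ is comparable to $1/h$. Put
$$U:=J^{2/d}\big(u\circ\Phi^{-1}-u|_{\partial S}\big),\qquad\mu:=J\,\Phi_\#\eta.$$
Then $MU=\mu$ in $S'$, and $U=0$ on $\partial S'$.

Let $r:=R^{-\gamma/(4d)}$. A cube of side $r$ in $B_{2d}$ is the image under $\Phi$ of a parallelepiped in $B_{CR}$. By thickness, this parallelepiped has volume at least $cR^{1-3\gamma/4}$. So $\mu$ and $\lambda$ agree on such cubes up to a factor $1+O(R^{-\gamma})$. It follows that $\mu(S')\le C$, and that
$$\Big|\int g\,d\mu-\int g\,d\lambda\Big|\le Cr\operatorname{Lip}(g)\tag{7.3}$$
for every Lipschitz function $g$ vanishing outside $S'$.

Let $v$ solve $Mv=\lambda$ in $S'$ with zero boundary values. By (M3), both $|U|$ and $|v|$ are at most $C\operatorname{dist}(\cdot,\partial S')^{1/d}$. We estimate $m:=\max|U-v|\le C$. Put $\kappa:=cm$, with $c$ so small that $\kappa\le1/2$ and $\kappa\max|v|\le m/4$.

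If $m=\max(v-U)$, put $g:=((1+\kappa)v-U-m/2)_+$. Applying (M2) to the level sets of $g$ and integrating gives $(1+\kappa)^d\int g\,d\lambda\le\int g\,d\mu$. If instead $m=\max(U-v)$, put $g:=(U-(1-\kappa)v-m/2)_+$. The same argument gives $\int g\,d\mu\le(1-\kappa)^d\int g\,d\lambda$.

In both cases $\max g\ge m/4$, and $g$ vanishes within distance $cm^d$ of $\partial S'$. By convexity of $U$ and $v$, we get $\operatorname{Lip}(g)\le Cm^{-d}$, and hence $\int g\,d\lambda\ge cm^{1+d(d+1)}$. Now (7.3) yields
$$\kappa\,m^{1+d(d+1)}\le Cr\,m^{-d}.$$
Since $r\le Ch^{-\gamma/(8d)}$, we conclude that $m\le\delta:=h^{-4\tau}$, for a suitable $\tau=\tau(d,\gamma)$.

Put $z:=\Phi(0)$. We have $\operatorname{dist}(z,\partial S')\ge c$. In the second case this is clear. In the first case, comparison on $B_1$ gives $\min v\le-1/2$, so $U(z)=\min U\le-1/4$, and (M3) applies.

By (M4), the matrix $H:=D^2v(z)$ lies between $cI$ and $CI$, and $D^3v$ is bounded near $z$. Since $U$ is convex and within $\delta$ of $v$, every $p'\in\partial U(z)$ is within $C\sqrt\delta$ of $\nabla v(z)$. So for $|y|\le c$,
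$$|U(z+y)-U(z)-p'\cdot y-q_H(y)|\le C\big(\delta+\sqrt\delta\,|y|+|y|^3\big).$$

Define $A$ by $q_A(x):=J^{-2/d}q_H(\Phi(x)-z)$. Then $\det A=\det H=1$. In the second case $H=I$, so $S$ is a sublevel set of $q_A$. If $q_A(x)\le k$, then $y:=\Phi(x)-z$ satisfies $|y|^2\le Ck/h$. For $k\in I_h$ we obtain
$$|\tilde u(x)-q_A(x)|\le Ck\Big(\frac{\delta h}k+\sqrt{\frac{\delta h}k}+\sqrt{\frac kh}\Big)\le Ck\,h^{-\tau/2}\le k\,h^{-\tau/4}.\qquad\square$$

PROOF OF THEOREM 7.2. Put $\beta:=\tau/2$. Let $u$ be a convex solution on $\mathbb R^d$. Subtracting an affine function, we may assume that $u\ge u(0)=0$. Put $S_t:=\{u<t\}$, and choose $\rho>0$ with $B_\rho\subset S_1$.

The set $S_1$ is bounded. Otherwise it contains $B_\rho+[0,\infty)e$ for some unit vector $e$. Then $\partial u$ is bounded on $Z:=B_{\rho/2}+[0,\infty)e$, so $\eta(Z)=Mu(Z)<\infty$. But for large $R$, the set $Z\cap B_R$ contains a parallelepiped with volume of order $R$. This contradicts Definition 7.1.

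By convexity, all the sets $S_t$ are bounded. For $t\ge1$ they contain $B_\rho$, so $\lambda(S_t)\ge c\rho^{d-1}\operatorname{diam}S_t$, and they are thick for large $t$. Their size is continuous in $t$ and tends to infinity. By Lemma 7.4, for every large $h$ there is $A_h\in\mathbf A$ such that $u$ has $\mathcal P(h,A_h)$.

If $h^{1-\tau}\le h'\le h$, then $I_h$ and $I_{h'}$ intersect. Summing (7.2) along the sequence $h^{(1-\tau)^{-j}}$, $j\ge0$, we find $A\in\mathbf A$ with $A_h=A+O(h^{-\tau/4})$. For large $x$, choose $h$ with $h^{1-\tau}=2q_A(x)$. Then $\mathcal P(h,A_h)$ gives (7.1).

Uniqueness for a given $A$ follows from (7.1) and Corollary 6.2.

It remains to prove existence. Fix $A\in\mathbf A$; constants may now depend on $A$. Let $S$ be a sublevel set of $q_A$, of large size $h_0$. It is thick. Solve $Mu=\eta$ in $S$ with zero boundary values, and subtract a supporting plane at 0. By Lemma 7.4, the resulting function $\tilde u$ has $\mathcal P(h_0,A_0)$ with $A_0:=A$.

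Suppose that $\tilde u$ has $\mathcal P(h_j,A_j)$, where $A/2\le A_j\le2A$ and $h_j$ exceeds a large constant $h^*$. Put $k:=h_j^{1-\tau}/2$. The set $\{\tilde u<k\}$ lies between $\{q_{A_j}<k/2\}$ and $\{q_{A_j}<2k\}$. It is therefore thick, and its size $h_{j+1}$ is comparable to $h_j^{1-\tau}$. In particular $h_{j+1}\le h_j/2$, and $I_{h_{j+1}}$ meets $I_{h_j}$.

Lemma 7.4 gives $\mathcal P(h_{j+1},A_{j+1})$ for some $A_{j+1}\in\mathbf A$. Summing (7.2) gives $A_{j+1}=A+O(h_{j+1}^{-\tau/4})$. If $h^*$ is large enough, this keeps $A_{j+1}$ between $A/2$ and $2A$. So the induction continues until $h_j\le h^*$.

The intervals $I_{h_j}$ cover $[C,h_0^{1-\tau}]$, for a constant $C$ independent of $h_0$. Consequently,
$$|\tilde u(x)-q_A(x)|\le C'(1+|x|^{2-\beta})\quad\text{whenever }2q_A(x)\le h_0^{1-\tau},$$
with $C'$ independent of $h_0$. For bounded $x$, this uses that $\tilde u$ is convex and nonnegative. As $h_0\to\infty$, a subsequence converges locally uniformly. By (M1), the limit solves $Mu=\eta$ on $\mathbb R^d$, and it satisfies (7.1). $\square$

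**8. Discussion.** Theorems 4.1 and 5.1 hold for every stationary random measure with sample intensity 1, whereas Theorem 7.2 needs a rate. Without a rate, Corollary 6.2 still shows that no other solution lies within $O(|x|^{2-\beta})$ of the stationary potential. We do not know whether more is true.

PROBLEM 8.1. Let $\eta$ be stationary with sample intensity 1. Is its stationary potential a.s. the only $u\in\mathbf C_1$ with $Mu=\eta$?

By Corollary 4.3, the stationary potential is the only candidate for an invariant monotone allocation rule. It comes from such a rule when the mean quadratic cost is finite [15, 17], but not for the planar Poisson process [16].

PROBLEM 8.2. Describe, in terms of $\eta$ alone, when the stationary potential comes from an allocation rule.

All our proofs use that the source measure is $\lambda$, since this is what makes Corollary 3.3 available.

PROBLEM 8.3. For which jointly stationary pairs of random measures is there a monotone transport from one to the other with sublinear displacement, and how many such transports are there?
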